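# Dilute-Limit Phase Boundary of a U(1)-Symmetric Hybrid Circuit of Qubits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the critical measurement rate of the U(1)-symmetric Haar-random qubit circuit at low charge density $\rho$. For $p\le c\rho^2$ we prove a volume law, with entropy density of order $\rho\ln(1/\rho)$. For $p\ge C\rho^2$ we prove an area law, with purification and charge sharpening in polylogarithmic time. The entanglement transition therefore exists and obeys $p_c\asymp\rho^2$, and the boundary $p_c\propto\rho(1-\rho)$ inferred from small systems fails asymptotically. The proofs use the exact Born rule, with no replica limit and no large on-site dimension.

## I. Introduction

Measurements can drive a random circuit from volume-law to area-law entanglement [1]. The same competition decides whether a mixed state purifies [2]. With a conserved charge there is also a sharpening transition at a rate $p_\#$, beyond which the measurements quickly reveal the charge [3,4].

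Chakraborty, Chen, Zabalo, Wilson and Pixley [5] resolved these transitions by charge sector for qubits. From chains of up to 48 sites they obtained $p_c=0.44\,\rho(1-\rho)$; see also Ref. [6]. Controlled analytical results use an infinite on-site dimension [3,4] or replica field theory [7]. Later work treats diffusive measurement rates [8], symmetry-breaking measurements and weak readout [9]. Clifford circuits offer no shortcut, since their U(1)-symmetric version has no volume-law phase under charge measurements [8]. To our knowledge, neither the existence of that phase for U(1)-symmetric qubits nor the dilute form of its boundary has been proved.

Our main findings are the following.

1. For $p\le c\rho^2$ there is a volume-law phase. Its entropy density is at least a fixed fraction of the thermal value. A maximally mixed state keeps extensive entropy for a stretched-exponential time.
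2. For $p\ge C\rho^2$ there is an area law, and every ancilla purifies. In particular $p_\#\le C\rho^2$.
3. Hence $p_c\asymp\rho^2$, which replaces the linear law of Ref. [5] as $\rho\to0$.

The closest rigorous work is that of McGinley, Ho and Malz [10] on shallow circuits without symmetry. We take from it the idea of expanding a Born-averaged norm in domain walls. We also adapt disagreement percolation [11], multiscale density estimates [12], Nash's argument [13] and a noncommutative martingale estimate [14]. Area laws were derived from classical decoupling in another setting in Ref. [15]. The main new step is that a domain wall must cut through a particle worldline or a collision, which costs a power of $\rho$.

## II. Model and Ancilla Probes

### A. Circuit and initial states

We use the brickwork circuit of Ref. [5] on a ring of $L$ qubits, and call an up spin a particle. The gates are independent and equal to
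$$e^{i\phi_0}\oplus u\oplus e^{i\phi_1}$$
on zero, one and two particles, with $u$ Haar in $U(2)$ and uniform phases. After each of $T$ layers, each occupation is measured with probability $p$. An outcome 1 is a *detection*. Two particles at one gate make a *collision*.

The initial state $\psi_0$ is pure on the system and a reference $R$. It may be random, independently of the circuit. We call it *admissible* if the mean distribution of its configuration is at most $\rho^{-1}$ times a mixture of uniform distributions on sectors with density in $[0.9\rho,1.1\rho]$.

This covers a Haar state in a sector, the purified maximally mixed state of a sector, and both ancilla protocols of Ref. [5]. Any state in the sector becomes admissible after enough layers, because the classical process below mixes. Our results therefore include the steady state.

We write $\overline S_X$ for the von Neumann entropy of $X$ in a trajectory, averaged over the circuit, the initial state and the Born outcomes.

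### B. Sum over histories

A *history* $\gamma$ assigns an occupation to every link $(x,t)$, where time $t$ lies between layers $t$ and $t+1$. For a record $m$ and a function $f$ of the history, put
$$|\gamma\rangle\!\rangle=\prod_gU_g(\gamma)\,|\gamma_T\rangle\otimes\langle\gamma_0|\psi_0\rangle,\qquad \psi_m[f]=\sum_{\gamma\sim m}f(\gamma)|\gamma\rangle\!\rangle .$$
The sum runs over histories consistent with $m$, and $\psi_m=\psi_m[1]$ is the unnormalized trajectory.

Distinct entries of a gate are uncorrelated. So if $f$ is independent of the gates,
$$\mathbb E\sum_m\|\psi_m[f]\|^2=\mathbf E|f|^2. \tag{1}$$
Here $\mathbb E$ averages over gates, measurement locations and $\psi_0$. The symbols $\mathbf E,\mathbf P$ refer to the classical exclusion process in which each gate swaps its sites with probability $1/2$ [3,4].

Let $\Delta_I(\gamma,\gamma')$ indicate that two histories agree on a set $I$ of links. Averaging over uniform phases on $I$ gives
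$$\Delta_I=\mathbb E_\theta\,e^{i\theta\cdot\gamma}e^{-i\theta\cdot\gamma'}. \tag{2}$$

### C. Coarse graining

Fix a large constant $N$. Let $\ell$ be the power of two with $N\le\rho\ell<2N$, and put $\tau=\ell^2$ and $M=\lceil L/\ell\rceil$. Constants $c,C$ never depend on $\rho,p,L,T$. They are also independent of $N$ wherever $N$ is displayed.

A cell $v=(i,j)$, with $j\ge0$, has $x_v=i\ell$ and $t_v=T-j\tau$. Its local coordinates are $((x-x_v)/\ell,(t-t_v)/\tau)$. In these coordinates:

- the cell is $[0,1]\times[-1,0]$;
- its test segment is $I_v=[0,1)\times\{0\}$;
- its box is $\Lambda_v=[-5,5]\times[-3,1]$.

If $\ell\nmid L$, the last column overlaps the first. An *$n$-animal* is a set of $n$ cells connected through edges or corners. At most $64^n$ of them contain a given cell.

Put $u_v=t_v-4\tau$. We only use cells for which $u_v$ is not before the initial time. A particle is *near* $v$ if it is within $\sqrt N\ell$ of $x_v$ at time $u_v$. With a small absolute constant $\kappa$, define
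$$Z_v=\sum_xe^{-\kappa|x-x_v|/\ell}\gamma(x,u_v).$$
A bound $Z_v\le\lambda N$ bounds the number of near particles, uniformly in $\rho$. Call $v$ *regular* if $Z_v\le\lambda_1N$ and $[x_v,x_v+\ell)$ holds at least $N/2$ particles at time $u_v$. Here $\lambda_1$ is an absolute constant.

The following classical facts are proved in Appendix A, for large $N$.

**Lemma 1.** For $n\le M^2$, the probability that some $n$-animal through a given cell has more than $n/8$ irregular cells is at most $C\rho^{-1}e^{-cn^{1/12}}$.

**Lemma 2.** Fix $\lambda,c_0>0$. Let $\mathcal A_v$ be an event at time $u_v$ that implies $Z_v\le\lambda N$. Let $\mathcal B_v$ concern only the paths of the near particles during $[u_v,u_v+5\tau]$ and the measurements on them. Suppose $\mathbf P(\mathcal B_v\mid\text{past})\le e^{-c_0N}$ on $\mathcal A_v$. Let $\mathcal F_v$ be the event that another particle enters $\Lambda_v$. Then, for every set $S$ of cells,
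$$\mathbf P\Big[\bigcap_{v\in S}\mathcal A_v\cap(\mathcal B_v\cup\mathcal F_v)\Big]\le e^{-c\sqrt N|S|}.$$

**Lemma 3.** Suppose $p\tau\ge1$. There are events called *alarms* at $v$, determined by the record, and an absolute constant $\lambda_3$, such that each of the following has probability at most $e^{-N|S|}$:

- every $v\in S$ is regular and has an alarm;
- every $v\in S$ has $Z_v>\lambda_3N$ and no alarm.

**Lemma 4.** Consider boundedly many particles, with starting points at local time $-4$ ranging over a compact set. Let $\mathcal G$ be a Borel set of families of paths on $[-3,1]$. Suppose independent Brownian motions lie in $\mathcal G$ with probability at least $1-\epsilon$ from all these starting points. Then $\mathcal G$ has a compact subset $\mathcal K$ with the following property. Any given neighborhood of $\mathcal K$ contains the rescaled lattice paths with probability at least $1-3\epsilon$, uniformly in the starting points, once $\rho$ is small enough.

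## III. Phase Diagram

**Theorem.** There are absolute constants $c_*,C_*,s_*,\rho_0>0$ with the following property. For each $\rho\le\rho_0$ there are $c_\rho,C_\rho>0$ such that, for $L\ge C_\rho$ and every admissible initial state:

**(a)** If $p\ge C_*\rho^2$, then for every interval $A$,
$$\overline S_R\le\varepsilon_T,\qquad \overline S_A\le C_\rho+\varepsilon_T,\qquad \varepsilon_T=C_\rho L^2e^{-c_\rho\min(T,L)^{1/12}}.$$

**(b)** If $p\le c_*\rho^2$, then for every interval with $C_\rho\le|A|\le L/2$ and every $T\ge C_\rho|A|$,
$$\overline S_A\ge s_*|A|\,\rho\ln(1/\rho).$$
Moreover, the maximally mixed state of the sector $Q=\rho L$ has mean entropy at least $s_*L\rho\ln(1/\rho)$ for all $T\le e^{c_\rho L^{1/12}}$.

No monotonicity in $p$ is assumed. Any boundary of the volume-law or area-law regime lies in $[c_*\rho^2,C_*\rho^2]$. Part (a) makes the sharpening ancilla of Ref. [5] pure at $T=2L$ as $L\to\infty$, so $p_\#\le C_*\rho^2$. Particle-hole symmetry gives the same results near full filling.

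The constants are chosen in this order: $N$, then the geometric scales below, then $c_*,C_*,\rho_0$.

## IV. The Area-Law Phase

### A. Cuts determined by the record

We work in local coordinates, with small scales $a,\sigma$. Call a history *good* at $v$ if its particles can be labelled so that those entering $\Lambda_v$ obey the following, at local times in $[-3,1]$ not later than $T$.

1. For each $z$ on the cell boundary, at most one visits $z+[-20a,20a]\times[-3\sigma,3\sigma]$.
2. None moves more than $a$ in a time $6\sigma$.
3. Each is detected in every time interval of length $\sigma$.

Two Brownian paths almost surely do not meet on the cell boundary, since planar Brownian motion misses points. Lemma 4 and compactness therefore give $a,\sigma$ such that, when $Z_v\le\lambda_3N$, the near particles violate 1 or 2 with probability at most $3e^{-N}$.

Condition 3 fails for them with probability at most $Ce^{-p\sigma\tau/2}$. This is below $e^{-N}$ for large $C_*$. Lemmas 2 and 3 now give
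$$\mathbf P[\text{every }v\in S\text{ is bad and has no alarm}]\le\delta^{|S|}, \tag{3}$$
where $\delta\to0$ as $N\to\infty$.

The *frame* of $v$ is the union of the boxes $Q_z=z+[-10a,10a]\times[-2\sigma,2\sigma]$ over its boundary. A link is *suspect* if two conditions hold: there is a detection within distance $a$ of it during the preceding time $\sigma$, and there is no simultaneous detection within distance $10a$. This depends only on the record. Goodness has two consequences.

*A nonsuspect link of the frame is occupied only if it is a detection.* If it is occupied, conditions 2 and 3 supply a recent detection within $a$. So there is a simultaneous detection within $10a$, and by condition 1 this is the same particle.

*A path of suspect links through a boundary point $z$ cannot leave $Q_z$.* The suspect links of $Q_z$ stay within $2a$ of a single particle, so the path cannot reach the sides. At a detection time of that particle there are no such links. Condition 3 then blocks the top and the bottom.

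For two histories with the same record, call $v$ *closed* if the record is consistent with some history good at $v$, and the two agree on all nonsuspect links of the frame. Otherwise $v$ is *open*. An open cell is bad for at least one of the two histories. A path of disagreeing links with diameter above two cells meets only open cells.

### B. Exchange of two replicas

At time $T$, measure some more sites outside $A$, including all those within distance $r$ of $A$. Append the outcomes to $m$. Let $B$ be the unmeasured remainder of the complement, and let $e_m^2$ be one minus the purity of $B$. Then
$$\|\psi_m\|^2e_m=2^{-1/2}\|(1-\mathrm{Swap}_B)\,\psi_m\otimes\psi_m\|. \tag{4}$$

Use the top $J=\min(\lfloor T/\tau\rfloor-5,M)$ rows of cells. We may assume that $r/\ell$ and $J$ are large, since $e_m\le1$. Call an animal *dangerous* if it joins $B$ either to $A$ or to the last row.

Expand $\psi_m\otimes\psi_m$ in pairs $(\gamma,\gamma')$. If no cluster of open cells is dangerous, exchange $\gamma$ and $\gamma'$ on every connected set of disagreeing links that touches $B$. This involution preserves the record, the disagreement set, the initial configurations and the product of gate amplitudes. On the final state it acts as $\mathrm{Swap}_B$. These pairs therefore cancel in (4).

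By inclusion–exclusion, the indicator of the remaining pairs is
$$\sum_{k\ge1}(-1)^{k+1}\sum_{\{\mathcal C_1,\dots,\mathcal C_k\}}\prod_i\mathbf 1[\mathcal C_i\text{ is a cluster of open cells}], \tag{5}$$
where the $\mathcal C_i$ are disjoint dangerous animals.

Call a record *quiet* if at most a quarter of the cells of each dangerous animal have alarms. A dangerous animal of size $n$ is of one of two kinds. Either $n\ge r/\ell-2$ and it contains one of $O(n)$ top cells close to the ends of $A$, or $n\ge J$. Lemmas 1 and 3 and a union bound show that the record fails to be quiet with probability at most
$$\epsilon(r)=C\rho^{-1}\big(e^{-c(r/\ell)^{1/12}}+Me^{-cJ^{1/12}}\big).$$

Consider a term of (5) with $n$ open cells in total. Write "open" as one minus "closed" and use (2). The term becomes a signed sum of at most $2^n$ averages of products $h(\gamma)h'(\gamma')$ with $|h|=|h'|=1$.

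Let $H(\gamma)$ indicate that at least $n/2$ of these cells are bad. On the support of the term,
$$H(\gamma)+(1-H(\gamma))H(\gamma')=1.$$
Insert this identity. By Cauchy–Schwarz and (1), the term contributes on quiet records a mean norm of at most
$$2^{n+1}\mathbf P[H=1,\ \text{quiet}]^{1/2}\le2^{n+1}(2^n\delta^{n/4})^{1/2}\le2(3\delta^{1/8})^n.$$
The middle step uses (3), since at least $n/4$ of the bad cells have no alarm.

The sum over (5) is thus at most $2(e^w-1)$, where $w=\sum_{\mathcal C}(3\delta^{1/8})^{|\mathcal C|}$. For large $N$ we have $w\le C(e^{-r/\ell}+Me^{-J})$. Using $e_m\le1$ when $w>1$, we find that the Born average of $e_m$ is at most $C\epsilon(r)$.

### C. Entropy

Measure the complement of $A$ one site at a time, in order of increasing distance from $A$. At the end $AR$ is pure. Hence $\overline S_{AR}$ is the sum of the mean mutual informations between $AR$ and each outcome, conditioned on the earlier outcomes.

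Before a given step, the state is within trace distance $e_m$ of a product between $B$ and $AR$. The outcome is a single bit. Continuity of conditional entropy [16] bounds its mutual information with $AR$ by $C\sqrt{e_m}$. Therefore
$$\overline S_{AR}\le C\sum_{0\le r\le L}\sqrt{\epsilon(r)}.$$
For empty $A$, only the second term of $\epsilon(r)$ is present. Since $S_A\le S_{AR}+S_R$, part (a) follows. ∎

## V. The Volume-Law Phase

### A. Chains of collisions

Fix histories $\gamma,\gamma'$ and a cell $v$. Its *three segments* are $I_v$ and the test segments of its right and lower neighbors.

A *probe* is a horizontal segment holding exactly one particle of $\gamma$ and at most one of $\gamma'$.

A *block* is a rectangle in $\Lambda_v$ whose vertical sides are empty in both histories. It is divided in time into a lower buffer, a core ending no later than $t_v$, and an upper buffer. We require that $\gamma$ have in the block either one particle, or two particles that collide in the core. If the core ends before $t_v$, so does the block. A block *links* any two probes lying on the bottom or top of its core.

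A *chain system* is a finite set of probes and blocks such that:

- each of the three segments contains a probe;
- every particle of $\gamma$ on a segment lies in a probe within that segment;
- any two probes are joined by a sequence of links.

Suppose chain systems exist for both $(\gamma,\gamma')$ and $(\gamma',\gamma)$. If the histories agree on one segment and disagree on another, then *some block links an agreeing probe to a disagreeing probe*. Indeed, a site of disagreement holds a particle of one history, and we follow that history's chain.

Given a dyadic grid, the *pattern* of a history records the particle number on each horizontal grid edge, whether each vertical grid edge is ever occupied, and whether each grid square contains a collision. Only times up to $T$ are recorded.

**Lemma 5.** There are a grid and a bounded set of *good patterns* on $\Lambda_v$, with spacing and bound independent of $\rho$, such that:

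1. Any two good patterns determine a chain system on the grid, valid for all pairs of histories with those patterns.
2. If $v$ is regular and $\rho$ is small, the near particles form a good pattern except with conditional probability $e^{-c_0N}$.

*Proof.* Call a finite family of continuous paths on $[-3,1]$ *generic* if the following hold.

- No three paths meet at a point.
- At every interior meeting, the difference of the two paths takes both signs in every neighborhood of the meeting time.
- At times $-1$ and $0$ the positions are distinct and are not integers.
- Each of the three segments is met by a path.
- Two of the paths stay in $(-4,4)$ during $[-3,0]$. One is left of $0$ at time $-2$ and right of $2$ throughout $[-1,0]$. The other is right of $2$ at time $-2$ and left of $0$ throughout $[-1,0]$.

Independent Brownian paths satisfy the first three conditions almost surely. For a regular cell, at least $N/2$ of them start in $[0,1]$. The last two conditions then fail with probability at most $5e^{-cN}$. Lemma 4 supplies a compact set $\mathcal K$ of generic families.

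Take $w,w'\in\mathcal K$. Let $\Gamma$ be the union of the graphs of $w$ within $(-4,4)\times(-3,0]$. Any path through one of the three segments, followed backward, must meet one of the two distinguished paths, because those two cross. So all points of $\Gamma$ on the segments lie in one component.

Call a point of $\Gamma$ *ordinary* if its time is dyadic and neither family has a meeting at that time. Such points are dense in $\Gamma$, and each lies in arbitrarily short probes.

Every $z\in\Gamma$ lies in a small rectangle whose sides avoid both families and which contains only the one or two paths of $w$ through $z$. If there is one path, any two ordinary points near $z$ are linked by a block. If there are two, any ordinary point just before $z$ is linked to any just after $z$, since the paths cross in between. In both cases all ordinary points near $z$ are joined by links. By connectedness, there is a chain system with dyadic coordinates.

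All its requirements are open conditions on $(w,w')$, and a crossing of lattice paths forces a collision. Compactness of $\mathcal K\times\mathcal K$ gives a finite list of systems and a Lebesgue number $\epsilon>0$. For each $(w,w')$, one system in the list is valid for all pairs within $\epsilon$ of it.

Choose a grid containing the whole list. Call a pattern good if it comes from a lattice family within $\epsilon$ of $\mathcal K$. Validity of a system depends only on the two patterns, which proves statement 1. Lemma 4 proves statement 2. ∎

In this section, a cell is *good* if it has a good pattern and $\Lambda_v$ contains no detection. For a regular cell, a near particle is detected with probability at most $Cp\tau$. This is below $e^{-N}$ for small $c_*$.

Let $f$ indicate that every $n$-animal through a prescribed set of anchor cells has at least $3n/4$ good cells. Lemmas 1, 2 and 5 give
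$$\mathbf P[f=0]\le(\#\text{anchors})\,C\rho^{-1}e^{-cn^{1/12}}. \tag{6}$$

### B. Cost of one block

Consider a block holding $k\in\{1,2\}$ particles of $\gamma$ and $k'$ particles of $\gamma'$. Let $\eta$ and $\eta'$ denote their incoming and outgoing configurations, which we call the *legs*. Let $I,I'$ be two probes linked by the block.

Define $O(\eta,\eta')$ by summing over pairs of histories inside the block with prescribed patterns and no detection. The summand is the amplitude of $\gamma$, times the conjugate amplitude of $\gamma'$, times $\Delta_I(1-\Delta_{I'})$.

**Lemma 6.** Averaging over the gates of the block,
$$\big|\mathbb E\,O(\eta_1,\eta_1')\overline{O(\eta_2,\eta_2')}\big|\le C\ell^{-k-k'-1/5}.$$
The average vanishes unless $\eta_1+\eta_2'=\eta_2+\eta_1'$ as occupation functions.

*Proof.* A *filtered propagator* is a product of gate layers and deterministic diagonal projectors, which keep the two end sites empty. Each pattern condition is a product of single-time indicators, or one minus such a product. So each buffer and the core is a signed sum of boundedly many filtered propagators. When $k=2$ we also insert the indicator of a collision in the core, which the pattern already implies.

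Appendix B proves two estimates. First, for a filtered $k$-particle propagator $K$ of duration at least $c\ell^2$ on at most $C\ell$ sites,
$$\mathbb E|K(y,x)|^{2q}\le C_{q,k}\,\ell^{-qk}. \tag{7}$$
Thus $\max|K|\le C\ell^{-k/2+\epsilon}$ in every fixed moment, for any $\epsilon>0$.

Second, regard the core as a tensor with $k$ incoming and $k$ outgoing indices, zero unless the positions are increasing. For every nontrivial bipartition of these indices, and diagonal contractions $V,W$ independent of the core,
$$\mathbb E\|VKW\|_{\rm cut}\le C\ell^{k/2-1/4}. \tag{8}$$
Here $\|\cdot\|_{\rm cut}$ is the operator norm of the resulting matrix.

The second moment involves four histories. Two of them, $\gamma_1$ and $\gamma_2'$, are unconjugated. On-site phases can be absorbed into the gates. Averaging over these phases imposes $\gamma_1+\gamma_2'=\gamma_2+\gamma_1'$ at the ends of the block and at both ends of the core.

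There are $O(\ell^{2(k+k')-1})$ configurations at the ends of the core in which $\gamma_1$ and $\gamma_2'$ share a site. By (7), each contributes $O(\ell^{-3(k+k')+\epsilon})$. They can therefore be added or removed within the claimed bound.

In every other configuration there is a unique matching of unconjugated and conjugated particles at equal sites. The probe conditions then depend only on the matching. They say that the particle of $\gamma_1$ in $I$ is matched to $\gamma_1'$, while that in $I'$ is matched to $\gamma_2$. Hence the indices of the core of $\gamma_1$ are split nontrivially.

For each of the boundedly many matchings, the sum over positions is a trace of four matrices, in the cyclic order $\gamma_1,\gamma_2,\gamma_2',\gamma_1'$. Each matrix is a core with its two buffers acting as diagonal weights. Use
$$|\operatorname{tr}X_1X_2X_3X_4|\le\|X_1\|_\infty\|X_2\|_2\|X_3\|_2\|X_4\|_2.$$
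The eight buffers give $\ell^{-2(k+k')+\epsilon}$ by (7). The first core gives $\ell^{k/2-1/4}$ by (8). The other cores give $C\ell^{k/2+k'}$, since they have bounded operator norm. The product proves the lemma for small $\epsilon$. ∎

### C. Domain-wall expansion

Take $A=[0,|A|)$ and $n=\lfloor|A|/(20\ell)\rfloor$, with anchors $(-1,0)$ and $(0,0)$. For a coefficient $\chi$ independent of the gates, define
$$\mathcal N(\chi)=\mathbb E\sum_m\Big\|\sum_{\gamma,\gamma'\sim m}\chi(\gamma,\gamma')\operatorname{tr}_{A^cR}|\gamma\rangle\!\rangle\langle\!\langle\gamma'|\Big\|_2 .$$
The phases in (2) can be absorbed into the gates, so
$$\mathcal N(\Delta_I\chi)\le\mathcal N(\chi),\qquad \mathcal N((1-\Delta_I)\chi)\le2\mathcal N(\chi). \tag{9}$$
We show that $\mathcal N(f\otimes f)\le\ell^{-cn}$.

**The wall.** Mark each cell as agreeing or disagreeing on its test segment. Top cells outside $A$ agree, because of the trace. Add a virtual row above the circuit, disagreeing over $A$ and agreeing elsewhere.

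Follow the interface from the left end of $A$ for $3n$ steps, with a fixed rule at crossings. It cannot terminate within this distance. The exploration is a decision tree with $O(n)$ agreement queries on each branch, and hence with $C^n$ leaves.

Each edge is either a *bulk edge* between two real cells, or a *top edge* above an agreeing cell inside $A$. Assign a bulk edge to its left or upper cell, and a top edge to its real cell. Each leaf then supplies an $n$-animal through an anchor.

**The blocks.** Sum over the sets of cells of this animal that are good for $\gamma$ and for $\gamma'$, at a cost $4^n$. Because of $f$, at least $n/2$ cells are good for both. Choose among them a set $\mathcal V$ of at least $cn$ cells whose boxes are mutually separated and avoid the ends of $A$ at time $T$.

Sum over both patterns at these cells, and over agreement or disagreement on every probe of their chain systems. This costs another $C^n$.

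At a bulk edge, each nonzero term has a block linking an agreeing probe to a disagreeing one. At a top edge, choose a block whose core ends on a probe of $I_v$; that probe agrees. Keep only these conditions. Drop all other agreement conditions using (9), again at a cost $C^n$.

**The upper boundary.** A bulk-edge block whose core ends at time $T$ lacks an upper buffer. We supply one by applying a discrete Fourier transform on each particle-number sector of its top, followed by random on-site phases. This unitary acts within $A$ or within $A^c$, so it preserves the norm. Its entries are $O(\ell^{-k/2})$, so Lemma 6 applies.

**The environment.** Once the patterns inside the chosen blocks are fixed, all remaining filters depend only on the outside histories and the legs. Each term has the form
$$G_m=\sum_{\boldsymbol\eta,\boldsymbol\eta'}\prod_{v\in\mathcal V}O_v(\eta_v,\eta_v')\,\operatorname{tr}_{A^cR}|\varphi_m(\boldsymbol\eta)\rangle\langle\varphi'_m(\boldsymbol\eta')|.$$
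The vectors $\varphi_m,\varphi_m'$ are independent of the gates in the blocks. Put $\|\varphi_m\|^2=\sum_{\boldsymbol\eta}\|\varphi_m(\boldsymbol\eta)\|^2$.

For fixed outgoing legs, the averaged outside gates define a sub-probability distribution on the outside histories, including the incoming legs. The argument for (1) therefore gives
$$\mathbb E\sum_m\|\varphi_m\|^2\le\prod_v(10\ell)^{k_v}, \tag{10}$$
and likewise for $\varphi'_m$.

Now average $\|G_m\|_2^2$ over the gates in the blocks. Each partial trace has norm at most $\|\varphi(\boldsymbol\eta)\|\|\varphi'(\boldsymbol\eta')\|$. Bound the resulting product of four norms by
$$\tfrac12\|\varphi(\boldsymbol\eta_1)\|^2\|\varphi'(\boldsymbol\eta_2')\|^2+\tfrac12\|\varphi(\boldsymbol\eta_2)\|^2\|\varphi'(\boldsymbol\eta_1')\|^2.$$
By the selection rule in Lemma 6, each of these two pairs of legs determines the other up to $C^{|\mathcal V|}$ choices. This yields
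$$\mathbb E_{\rm blocks}\|G_m\|_2^2\le\|\varphi_m\|^2\|\varphi_m'\|^2\prod_vC\ell^{-k_v-k_v'-1/5}. \tag{11}$$

A top-edge block, taken without an upper buffer, also obeys (11). The selection rule still holds, and (7) bounds its second moment by $C\ell^{-k-k'}$. Its outgoing configurations lie in $A$, so the Hilbert–Schmidt product forces $y_1=y_2$ and $y_1'=y_2'$. The agreeing probe then forces $y_1$ and $y_2'$ to share a site. Only a fraction $O(1/\ell)$ of pairs do so, and the norms of $\varphi,\varphi'$ do not depend on these configurations. This supplies the extra factor.

Equations (10) and (11), with Cauchy–Schwarz, give $\mathbb E\sum_m\|G_m\|_2\le(C\ell^{-1/10})^{|\mathcal V|}$. For small $\rho$ this beats all the factors $C^n$:
$$\mathcal N(f\otimes f)\le C^n\ell^{-|\mathcal V|/10}\le e^{-s},\qquad s=cn\ln\ell. \tag{12}$$

### D. Entanglement and purification

Let $P_m$ project onto the eigenvalues above $e^{-s}$ of the normalized state of $A$. Its rank is at most $e^s$. Split $\psi_m=\psi_m[f]+\psi_m[1-f]$. Then (1), (6) and (12) give
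$$\mathbb E\sum_m\|P_m\psi_m\|^2\le2e^{s/2}e^{-s}+2\mathbf P[f=0]\le\tfrac12$$
for large $|A|$. The remaining eigenvalues contribute $\overline S_A\ge s/2$. Since $n\asymp\rho|A|$, this is the first claim of part (b).

For the maximally mixed state, let $A$ be the whole ring and take $n=\lfloor L/(20\ell)\rfloor$. Prepend unmeasured layers, so that a row $J=\lceil T/\tau\rceil$ and the time $5\tau$ before it are part of the circuit. Let the reference also record the configuration on row $J$. The state there is already diagonal, so neither change affects the system.

Now the virtual row disagrees everywhere and row $J$ agrees everywhere. The signed number of interface edges crossing column 0 is therefore one. Loops shorter than $3n$ are contractible and contribute zero to this count.

We may thus write $1$ as a signed sum of $2(J+1)$ indicators. Each says that an oriented interface crosses column 0 at a given height and does not close in fewer than $3n$ steps. Each is a decision tree of the kind just treated, and agreement on row $J$ is dropped by (9).

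Take all cells of column 0 as anchors. Equations (6) and (12) acquire a factor $O(J)$, which is harmless for $T\le e^{c_\rho L^{1/12}}$. The same entropy bound completes part (b). ∎

## VI. Interpretation of the Phase Boundary

Neighboring particles are $1/\rho$ sites apart and meet after a diffusion time $1/\rho^2$. Each particle is detected at rate $p$. The transition is set by the competition of these two rates.

A particle spreads over about $1/\rho$ sites between encounters. It therefore acts as a qudit of large dimension, which explains the factor $\ln(1/\rho)$ in the entropy.

The runs of Ref. [5] at density $1/12$ contain at most four particles. Our constants are not explicit, so the theorem does not dispute the rates measured there. It excludes their extrapolation by a linear law: $p_c/[\rho(1-\rho)]$ tends to zero.

The theorem also shows that $p_c$ varies with density. Such a dependence underlies the Harris argument of Ref. [8] for a change of universality class.

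## VII. Conclusion

The dilute U(1)-symmetric qubit circuit has both entanglement phases, and the boundary between them is of order $\rho^2$. We have not obtained a volume law at half filling, a lower bound on $p_\#$, or any critical exponent of the transition at fixed density. Whether $p_c/\rho^2$ converges, and whether $p_\#<p_c$ for qubits, remain open.

## Appendix A: Classical Estimates

Label the particles by following the random swaps. The position of the gate that a particle enters performs a simple random walk. Different particles take independent steps, except at a collision, where their steps are opposite.

Since $\cosh(\lambda-\lambda')\le e^{\lambda^2+\lambda'^2}$, a stopped exponential supermartingale gives, for any fixed set of particles and $d_i\ge1$,
$$\mathbf P[\text{each particle }i\text{ moves }d_i\ell\text{ within time }5\tau]\le\prod_i2e^{-cd_i^2}. \tag{A1}$$

Random swaps preserve the strong Rayleigh property, which implies negative association [17]. Hence, starting from a fixed configuration or a uniform sector, and for $\beta$ of one sign,
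$$\mathbf E\,e^{\sum_x\beta(x)\gamma(x,t)}\le\exp\sum_x(e^{\beta(x)}-1)\,\mathbf E\gamma(x,t). \tag{A2}$$
The usual Chernoff bounds follow.

**Proof of Lemma 1.** By admissibility, it suffices to treat a uniform sector, at a cost $\rho^{-1}$. Extend this stationary process into the past.

Let $\alpha_v$ be either the weight in $Z_v$ or the indicator of $[x_v,x_v+\ell)$. Put
$$Y_v=\frac{\sum_x\alpha_v(x)\gamma(x,u_v)}{\rho\sum_x\alpha_v(x)}.$$
Choose $\lambda_1$ so that $v$ is regular when $|Y_v-1|\le1/2$ for both weights. For each weight we show that at most $n/16$ cells violate this.

For dyadic $r$, group the cells into nested $r\times r$ squares. Let $Y_v^r$ be the conditional expectation of $Y_v$, given the history up to $(r-1)\tau$ before the earliest $u_{v'}$ in its square. Then $Y_v^1=Y_v$. Gaussian bounds for simple random walk show that $Y_v^r$ is linear in the occupations, with nonnegative weights at most
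$$\frac{C}{N\sqrt r}\exp\Big(-\frac{c|x-x_v|}{\ell\sqrt r}\Big).$$

Stop at the largest dyadic $r_*\le\sqrt n$. By (A2), all cells within distance $n$ of the given cell have $|Y_v^{r_*}-1|\le1/4$, except with probability $Cn^2e^{-cNn^{1/4}}$.

Say that $v$ *fails* at scale $r<r_*$ if $Y_v^{2r}\le2$ and $|Y_v^r-Y_v^{2r}|>c_1r^{-1/8}$. Choose $c_1$ so that these tolerances sum to at most $1/4$. A cell that never fails then has $|Y_v-1|\le1/2$.

Take $j$ cells in distinct $r$-squares, and fix the signs of their deviations. Keep a quarter of them, with a common sign and a common parity of the row of squares. Within one row, their summed weights are at most $C/(N\sqrt r)$. Different retained rows involve nonoverlapping time intervals. Successive conditioning and (A2) bound the probability that all $j$ cells fail by
$$2^je^{-cNr^{1/4}j}.$$

If more than $n/16$ cells of an animal fail at some scale, then more than $n/(32r)$ fail at one scale $r$. So $j=\lceil n/(32r^3)\rceil$ of them lie in distinct squares. List these along a tour of the animal of length at most $2n$. The number of possible lists is at most $(Cn/j)^{2j}\le(C'r^3)^{2j}$.

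For large $N$, the probability at scale $r$ is therefore at most $e^{-r^{1/4}j}\le e^{-(n/32)^{1/12}}$. Summing over scales finishes the proof. ∎

**Proof of Lemma 2.** At a cost $2^{|S|}$, specify which of $\mathcal B_v,\mathcal F_v$ occurs at each cell. Keep a tenth of the cells, with a common type and a common row index modulo five. Successive conditioning reduces the problem to one row.

For type $\mathcal B$, enlarge the event to include a near particle moving more than $\sqrt N\ell$. There are at most $\lambda Ne^{\kappa\sqrt N}$ near particles, so by (A1) the probability is still at most $e^{-cN}$. The enlarged events are independent for cells more than $5\sqrt N$ columns apart. This gives the bound.

For type $\mathcal F$, assign to each cell an entering particle, initially at distance $d_v\ell$ with $d_v\ge\sqrt N$. If $d$ is the largest distance assigned to one particle, that particle serves at most $4d$ cells. Their distances sum to at most $4d^2$.

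By (A1), an assignment has probability at most $\prod_v2e^{-2\kappa d_v}$, for a small absolute $\kappa$. This fixes $\kappa$. Summing over assignments gives at most $2e^{-\kappa\sqrt N}Z_v\le2\lambda Ne^{-\kappa\sqrt N}$ per cell. ∎

**Proof of Lemma 3.** Let $D_v$ be $(p\tau)^{-1}$ times the sum of $e^{-\kappa|x-x_v|/\ell}$ over detections during $(u_v,u_v+\tau]$. Different rows use disjoint time intervals, so it suffices to take $S$ in one row.

The summed weight $\alpha=\sum_{v\in S}e^{-\kappa|x-x_v|/\ell}$ is bounded, and $\ln\alpha$ is $(\kappa/\ell)$-Lipschitz. One-particle evolution for a time up to $\tau$ therefore changes $\alpha$ by at most a constant factor.

Average first over the independent measurement locations. Then apply Jensen's inequality to the time average, and finally apply (A2). For a small absolute $\theta>0$ this gives
$$\mathbf E[e^{\theta\sum D_v}\mid\text{past}]\le e^{C\sum Z_v},\qquad \mathbf E[e^{-\theta\sum D_v}\mid\text{past}]\le e^{-c\sum Z_v}.$$
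Define an alarm by $D_v>\lambda_2N$. Markov's inequality proves both claims on choosing $\lambda_2$ and then $\lambda_3$ large. ∎

**Proof of Lemma 4.** The distance between two particles, measured between their gates, increases by two at a collision. Otherwise it has martingale increments. The mean number of collisions in time $5\tau$ is thus $O(\sqrt\tau)$, and the rescaled covariations vanish. By the martingale invariance principle, the paths converge to independent Brownian motions along any convergent sequence of starting points.

On $[-3,1]$, the Brownian law is continuous in total variation as a function of the starting points at time $-4$. Inner regularity and a finite cover give one compact $\mathcal K\subset\mathcal G$ with probability at least $1-2\epsilon$ from all starting points. Weak convergence along subsequences gives the uniform lattice statement. ∎

## Appendix B: Few-Particle Propagators

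### 1. Proof of Eq. (7)

Embed the interval in an infinite chain. The added gates contribute only an overall phase. Put $d=qk$ and
$$X_t=\mathbb E\,(K_t|x\rangle\langle x|K_t^\dagger)^{\otimes q}.$$
Let $P_b$ average over conjugation by the gate on bond $b$, acting on all $q$ copies. It is an orthogonal projection for the Hilbert–Schmidt norm. Define $\mathcal E(X)=\sum_b\|(1-P_b)X\|_2^2$.

Every layer and every filter acts on $X_t$ as an orthogonal projection. The squared norms of successive increments therefore sum to the loss in $\|X\|_2^2$. In each invariant sector, at most $2d$ bonds of a layer act nontrivially. Applying these two facts to consecutive layers gives
$$\mathcal E(X_t)\le C(\|X_t\|_2^2-\|X_{t+2}\|_2^2). \tag{B1}$$

The operator $X=X_t$ is positive, has trace at most one, and commutes with common on-site phases. Its blocks have dimension at most $d!$. Hence $\|X\|_2^2\le C\sum_\xi g(\xi)^2$, where $g(\xi)=X(\xi,\xi)$ and $\xi$ is a configuration of all $q$ copies.

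The diagonal $\bar g$ of $P_bX$ differs from $g$ in $\ell^2$ by at most $\|(1-P_b)X\|_2$. It has two properties.

- It is invariant under exchanging the two sites of $b$ in all copies.
- Suppose one site of $b$ is occupied in $r\ge2$ copies and the other is empty in all copies. Then $\bar g(\xi)\le\sum_{i=1}^r\bar g(\xi^i)$, where $\xi^i$ has the $i$th of these particles moved across $b$.

For the second property, Schur's lemma makes $P_bX$ scalar on the symmetric subspace of the $r$ copies. So $\bar g(\xi)$ equals the expectation in the symmetric combination of the $\xi^i$. Positivity bounds this by the stated sum.

Boundedly many such local moves turn any configuration into configurations on $d$ distinct sites. For a set $y$ of $d$ sites, let $F(y)$ be the sum of $g$ over configurations occupying exactly $y$. We obtain
$$\|X\|_2^2\le C\|F\|_2^2+C\mathcal E(X),\qquad\|\nabla F\|_2^2\le C\mathcal E(X),\qquad\|F\|_1\le1.$$
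Here $\nabla$ moves one occupied site to an empty neighbor.

Replace the ordered coordinates $y_i$ by $y_i-i$, and extend $F$ symmetrically to $\mathbb Z^d$. Nash's inequality there [13],
$$\|F\|_2^{2+4/d}\le C\|\nabla F\|_2^2\|F\|_1^{4/d},$$
together with $\mathcal E(X)\le C$, gives $\|X\|_2^{2+4/d}\le C\mathcal E(X)$. With (B1), this implies $\|X_t\|_2^2\le Ct^{-d/2}$.

Finally, split $K$ into two independent halves. Then $\mathbb E|K(y,x)|^{2q}$ is the Hilbert–Schmidt product of a forward and a backward operator of this form. It is at most $Ct^{-qk/2}$, which proves (7). ∎

### 2. Proof of Eq. (8)

Let the interval have $D\le C\ell$ sites. Across the cut between incoming and outgoing indices, the norm is bounded. This settles $k=1$.

For $k=2$, moving one index across a cut increases the norm by at most a factor $\sqrt D$. This settles the cuts that isolate one index. It remains to treat one incoming and one outgoing index on each side.

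Condition on everything except the phases $\phi_1$, writing $\phi_g$ for that of gate $g$. Decompose by the last collision:
$$VKW=\sum_ge^{i\phi_g}|v_g\rangle\langle u_g|.$$
Here $\|u_g\|\le1$, and $u_g$ depends only on phases in earlier layers. The vector $v_g$ describes the later collision-free evolution and depends on no $\phi_1$.

Let $B_t$ be the collision-free propagator from time $t$ to the end, including $V$. Unitarity of layer $t$ gives
$$B_{t-1}B_{t-1}^\dagger+\sum_{g\in\text{layer }t}|v_g\rangle\langle v_g|\le B_tB_t^\dagger.$$
Telescoping yields $\sum_g|v_g\rangle\langle v_g|\le1$.

Across the cut, the tensor becomes $X=\sum_gX_g$ with $X_g=e^{i\phi_g}\hat v_g\otimes\hat u_g$. The hats denote $D\times D$ matrices, and $\|\hat u_g\|_2\le1$. Taking partial traces in the last inequality gives
$$\sum_g\hat v_g\hat v_g^\dagger\le D,\qquad\sum_g\hat v_g^\dagger\hat v_g\le D,\qquad\sum_g\|v_g\|^2\le D^2.$$

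Order the gates by time, and let $Y_g$ be the partial sum before $g$. Write $\|\cdot\|_4$ for the Schatten norm. Averaging over $\phi_g$ gives
$$\mathbb E\|Y_g+X_g\|_4^4-\mathbb E\|Y_g\|_4^4=\mathbb E\big[2\operatorname{tr}Y_gY_g^\dagger X_gX_g^\dagger+2\operatorname{tr}Y_g^\dagger Y_gX_g^\dagger X_g+\|X_g\|_4^4\big].$$
We have $X_gX_g^\dagger\le\hat v_g\hat v_g^\dagger\otimes1$, which is deterministic under the conditioning. The martingale property gives $\mathbb EY_gY_g^\dagger\le\mathbb EXX^\dagger$. The same bounds hold with the factors reversed. Summing over $g$,
$$\mathbb E\|X\|_4^4\le4D\,\mathbb E\|X\|_2^2+\sum_g\|v_g\|^2\le(4D+1)D^2.$$
Therefore $\mathbb E\|X\|_\infty\le CD^{3/4}$, which is (8). ∎
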